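\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\Ex}{\mathop{\bf E}}
\newcommand{\hub}{\mathop{\rm hub}}
\newcommand{\cP}{{\cal P}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Connected 0-Extensions and the Optimal Expected Distortion\\
in Steiner Point Removal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $0$-extension assigns every vertex of a weighted graph to one of $k$ terminals.
If all its classes are connected, then contracting them gives a minor on the terminals.
The Steiner point removal problem asks how well such a minor can preserve the distances between terminals.

Englert, Gupta, Krauthgamer, R\"acke, Talgam-Cohen, and Talwar found a random minor of expected distortion $O(\log k)$.
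Their argument bounds the stretch of every edge.
By a recent integrality gap of Chen and Zhu for the minimum $0$-extension problem,
no argument of this kind can improve the exponent of $\log k$.

We prove that the optimal expected distortion is $\Theta(\sqrt{\log k})$.
For the upper bound we allow large classes, show that they are rare,
and join them by a sparse random family of paths which gives short detours in the minor.
For the lower bound we combine sampling with Stallings foldings.
This also removes the $\log\log k$ factors from the lower bound of Chen and Tan.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected graph with positive edge-lengths and shortest path metric $d$,
and let $T\subseteq V$ be a set of $k\geq 2$ {\em terminals}.
A {\em retraction} is a map $\pi:V\to T$ fixing every terminal.
The semimetrics $(x,y)\mapsto d(\pi(x),\pi(y))$ are exactly the {\em $0$-extensions} of $(T,d)$ to $V$.
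Karzanov~\cite{Kar98} introduced the problem of finding a $0$-extension of minimum cost,
together with its LP-relaxation over all metric extensions.
He and Hirai~\cite{Hirai} showed that, for the metric of a fixed unweighted graph,
the problem is polynomially solvable if that graph is orientable modular, and is NP-hard otherwise.
For general metrics the relaxation is not exact,
and one wants to know how much is lost when all nonterminal vertices are eliminated.

We study this loss for distances.
Call $\pi$ {\em connected} if every {\em class} $\pi^{-1}(t)$ induces a connected subgraph.
Contracting the classes then gives a minor $M_\pi$ of $G$ with vertex set $T$.
Give each edge $st$ of $M_\pi$ the length $d(s,t)$, and let $d_\pi$ be the resulting shortest path metric.
We always have $d_\pi\geq d$ on $T$.
The ratio $d_\pi(s,t)/d(s,t)$ is the {\em distortion} of the pair $s,t$,
and the {\em Steiner point removal problem} is to make it small.
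There are two standard versions.
\begin{description}
\item[Worst-case:] Find a connected retraction $\pi$ with $d_\pi(s,t)\leq\gamma\, d(s,t)$ for all $s,t\in T$.
\item[Expected:] Find a random connected retraction $\pi$ with $\Ex d_\pi(s,t)\leq\gamma\, d(s,t)$ for all $s,t\in T$.
\end{description}
Let $\gamma_{\max}(k)$ and $\gamma(k)$, respectively, be the least $\gamma$ achievable for all graphs with $k$ terminals.
Clearly $\gamma(k)\leq\gamma_{\max}(k)$.

Gupta~\cite{Gupta} initiated the subject by obtaining distortion $8$ for trees, which is optimal~\cite{CXKR}.
Constant distortion is now known for every proper minor-closed class~\cite{CCLMST}.
For general graphs, the first logarithmic bound was proved in the expected version.
\begin{Thm}[\cite{EGKRTT}]\label{thm:englert}
$\gamma(k)=O(\log k)$.
\end{Thm}
After polylogarithmic bounds by Kamma, Krauthgamer, and Nguyen~\cite{KKN} and by Cheung~\cite{Cheung},
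Filtser reached the same bound in the worst case.
\begin{Thm}[\cite{Filtser}]
$\gamma_{\max}(k)=O(\log k)$.
\end{Thm}
The first unbounded lower bound is due to Chen and Tan.
\begin{Thm}[\cite{ChenTan}]
$\gamma_{\max}(k)\geq \sqrt{\log k}/(\log\log k)^{O(1)}$.
\end{Thm}
To our knowledge these are the best previous bounds, and they leave the following question.
\begin{quote}
{\em Does the removal of Steiner points cost a factor $\log k$, or only $\sqrt{\log k}$?}
\end{quote}
The theory of $0$-extensions points to the first answer.
Theorem~\ref{thm:englert} is proved by finding a random $\pi$ with
\begin{equation}\label{eqn:edgewise}
\Ex d(\pi(x),\pi(y))\leq \gamma\, d(x,y)\quad (x,y\in V),
\end{equation}
and summing this along a shortest path.
A constant $\gamma$ for which (\ref{eqn:edgewise}) is always achievable
bounds the integrality gap of Karzanov's relaxation.
This gap is $O(\log k/\log\log k)$~\cite{FHRT}.
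Improving on \cite{CKR,ST}, Chen and Zhu~\cite{ChenZhu} have just shown that,
for every $\epsilon>0$, it is $\Omega(\log^{1-\epsilon}k)$ for infinitely many $k$.

Our main result is that, for expected distortion, the second answer is nevertheless the correct one.
\begin{Thm}\label{thm:main}
$\gamma(k)=\Theta(\sqrt{\log k})$.
\end{Thm}
\begin{Cor}
\begin{itemize}
\item[{\rm (1)}] For any probability distribution on pairs of distinct terminals,
some minor $M_\pi$ has average distortion $O(\sqrt{\log k})$.
\item[{\rm (2)}] There are $O(\log k)$ minors $M_\pi$ such that every pair has distortion $O(\sqrt{\log k})$ in one of them.
\item[{\rm (3)}] $\gamma_{\max}(k)=\Omega(\sqrt{\log k})$.
\end{itemize}
\end{Cor}
Here (2) follows from independent sampling and Markov's inequality.
We do not improve the upper bound on $\gamma_{\max}(k)$; see Section~\ref{sec:concluding}.

\paragraph{Overview.}
Let $\alpha$ be about $\sqrt{\log k}$.
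Suppose first that every vertex is within distance $L$ of $T$.
Given a path $P$ of length $L$, we want to travel between the classes of its ends at cost $O(\alpha L)$.
Take a Voronoi partition with exponential shifts of mean $L/\alpha$, as in \cite{MPX}.
Then $P$ meets $O(\alpha)$ cells, and cells have radius $O(\alpha L)$.
Following $P$ from cell to cell costs $O(\alpha^2L)$, which is the known logarithmic bound.
It costs only $O(\alpha L)$ if the centers of these cells are within $O(L)$ of $P$.

The key observation is that distant centers are rare.
A center that captures a vertex from distance $rL$ must have a large shift.
Such centers are therefore fewer, by a factor $e^{\Omega(\alpha r)}$,
than the paths that can be sampled at random while rarely coming close to each other.
We take such a sample, and give each sampled path to the cell at one of its ends.
This creates an edge of the minor, which we call a link.
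The links form a graph of degree $e^{\Omega(\alpha r)}$ on at most $e^{\alpha^2}$ centers.
Hence almost every link lies on a cycle of $O(\alpha/r)$ links.
The path $P$ might itself have been sampled, so it has a detour of $O(\alpha/r)$ links, each of length $O(rL)$.
The total is $O(\alpha L)$ for every $r$.
Since the detour does not follow $P$, the obstruction to (\ref{eqn:edgewise}) does not apply.

In general the distance to $T$ varies.
As in \cite{CKR,EGKRTT}, we divide the vertices according to its order of magnitude.
A small cell may then be attached to its terminal through a large cell of a lower scale.
We handle this by passing the shifts from each scale to the next,
so that a distant terminal is again a rare one.

\paragraph{Organization.}
Section~\ref{sec:pre} contains reductions and two standard lemmas.
In Section~\ref{sec:cells} we construct the cells and prove that distant centers are rare.
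In Section~\ref{sec:links} we add the links and obtain the upper bound.
In Section~\ref{sec:lower} we prove the lower bound.

\paragraph{Notation.}
$G[X]$ is the subgraph induced by $X$.
A path is often identified with its vertex set.
Two parallel edges of a multigraph form a cycle of length $2$.
Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\section{Preliminaries}\label{sec:pre}

\subsection{Reductions}
A graph has finitely many retractions.
By the minimax theorem and continuity, the upper bound in Theorem~\ref{thm:main} follows from the next statement.
\begin{Prop}\label{prop:main}
Let $\lambda$ be a positive probability distribution on the pairs of distinct terminals.
There is a connected retraction $\pi$ with
\[
\sum_{st}\lambda(st)\,\frac{d_\pi(s,t)}{d(s,t)}=O(\sqrt{\log k}).
\]
\end{Prop}
We simplify $G$ in two steps.
Krauthgamer, Nguyen, and Zondiner~\cite{KNZ} showed that $G$ has a minor with $O(k^4)$ vertices
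that contains $T$ and, with suitable edge-lengths, preserves all distances in $T$.
A connected retraction of this minor lifts to $G$:
undo the contractions, and give the deleted vertices one by one to adjacent classes.
This only adds edges to $M_\pi$.
So we may assume that $G$ has $k^{O(1)}$ edges.

Next scale the lengths to be at least $1$ and round them up to integers.
This changes distances by a factor at most $2$.
Subdivide every edge into edges of unit length.
A connected retraction of the subdivision sends each new vertex to the image of one end of its edge.
Hence it restricts to a connected retraction of $G$ with the same minor.
Thus, in Sections~\ref{sec:cells} and~\ref{sec:links}, we assume:
\begin{equation}\label{eqn:assume}
\mbox{$G$ has unit edge-lengths and is a subdivision of a graph with $k^{O(1)}$ edges.}
\end{equation}

\subsection{Exponential shifts and short cycles}
The first lemma is from \cite{MPVX}.
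The second is a bipartite Moore bound (see \cite{Hoory});
the use of such bounds to preserve distances goes back to spanners~\cite{ADDJS}.
We include the short proofs.
\begin{Lem}\label{lem:shift}
Let $a_1,\ldots,a_l$ be reals, and let $\xi_1,\ldots,\xi_l$ be independent exponential variables of mean $1$.
Let $Z$ be the number of $i$ for which $a_i+\xi_i$ is within $2$ of the maximum.
Then $\Ex Z^2\leq 110$.
\end{Lem}
\begin{proof}
Let $1\leq t<l$.
Condition on the $(t+1)$-st largest value, and on the indices of the $t$ larger values.
By memorylessness, these $t$ values exceed it by independent amounts,
each stochastically at least an exponential variable of mean $1$.
If $Z>t$, then all these amounts are at most $2$.
Hence $\Pr[Z>t]\leq(1-e^{-2})^t$, and $\Ex Z^2\leq 2e^4<110$.
\end{proof}

\begin{Lem}\label{lem:moore}
Let $b,\kappa$ be positive integers.
A bipartite multigraph with sides $A,B$, where $|B|<b^\kappa$,
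and with no cycle of length at most $4\kappa$ has at most $|A|+b|B|$ edges.
\end{Lem}
\begin{proof}
Repeatedly delete a vertex of $A$ of degree at most $1$, or a vertex of $B$ of degree at most $b$.
If all vertices are deleted, the bound follows.
Otherwise, in the remaining graph, at least $b^\kappa$ nonbacktracking walks of length $2\kappa$ start at some vertex of $B$.
They end at distinct vertices of $B$, which is impossible.
\end{proof}

\section{Cells and hubs}\label{sec:cells}
In this section we cut $G$ into bands, and shortest paths into segments.
We then partition each band into cells.
The two main properties are:
\begin{itemize}
\item A typical segment meets $O(\sqrt{\log k})$ cells (Lemma~\ref{lem:cells}).
\item Vertices that are sent far away are sent to few places (Proposition~\ref{prop:hubs}).
\end{itemize}
Their proofs are given in Section~\ref{subsec:proof_cells}.

\subsection{Bands and segments}
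Let $D(x):=d(x,T)$.
For every $x\notin T$, fix a neighbor $x^-$ with $D(x^-)=D(x)-1$.
For $j\geq0$, let $L_j:=2^j$, and let $\theta_j$ be an integer with $L_j\leq\theta_j<2L_j$, to be chosen below.
Define the {\em band} $V_j$ and its set $X_j$ of {\em exits} by
\[
V_j:=\{x\mid \theta_j\leq D(x)<\theta_{j+1}\},\qquad X_j:=\{x\mid D(x)=\theta_j\}.
\]
The bands partition $V\setminus T$.
If $y\in X_j$, then $y^-\in V_{j-1}$ for $j\geq1$, and $y^-\in T$ for $j=0$.
Let $d_j$ be the distance in $G[V_j]$; it may be infinite.
For $x\in V_j$, let $x^\downarrow$ be the vertex of $X_j$ in the sequence $x,x^-,x^{--},\ldots$. Then
\begin{equation}\label{eqn:down}
d_j(x,x^\downarrow)\leq 4L_j.
\end{equation}

Fix a directed shortest path for each pair $st$ of terminals.
A {\em run} is a maximal subpath inside one band $V_j$.
Split each run into vertex-disjoint subpaths of $L_j$ vertices, the last one possibly shorter.
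These subpaths are the {\em segments} of $st$.
Let $\cP_j$ be the family of all segments in $V_j$, where segments of different pairs count as different members.
A segment $P$ of $st$ gets the weight $\omega(P):=\lambda(st)/d(s,t)$.
Let $\Omega_j:=\sum_{P\in\cP_j}\omega(P)$.
\begin{Lem}\label{lem:theta}
The integers $\theta_j$ can be chosen so that $\sum_j L_j\Omega_j\leq2$.
\end{Lem}
Fix such a choice.
Along each subdivided edge in (\ref{eqn:assume}), the function $D$ first increases and then decreases,
and takes each value at most twice.
So this edge meets $V_j$ in at most two subpaths, each with at most $4L_j$ vertices.
Hence $|X_j|$ and $|\cP_j|$ are $k^{O(1)}$.
Choose an integer $\alpha=O(\sqrt{\log k})$, larger than a sufficiently large absolute constant, such that
\[
n:=e^{\alpha^2}\geq 4\max\{|X_j|,|\cP_j|\}\quad(j\geq0).
\]
Define a probability distribution $\mu$ on each nonempty $\cP_j$ by
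\[
\mu(P):=\frac{\omega(P)}{2\Omega_j}+\frac1{2|\cP_j|}.
\]
For $P\in\cP_j$, define its {\em neighborhood} and its {\em local mass} by
\[
{\cal N}(P):=\{Q\in\cP_j\mid d_j(P,Q)\leq L_j\},\qquad m(P):=\mu({\cal N}(P)).
\]
Here $d_j(P,Q)$ is the minimum distance between a vertex of $P$ and a vertex of $Q$.
We have $1/n\leq\mu(P)\leq m(P)\leq1$.
\begin{Lem}\label{lem:mass}
There is a nonnegative function $a$ on $X_j$ of total sum at most $1$ with the following property.
For every $P\in\cP_j$ and $x\in P$, some $y\in X_j$ satisfies $d_j(x,y)\leq9L_j$ and $a(y)\geq m(P)$.
\end{Lem}

\subsection{Cells, routes, and hubs}
We define two weights $w$ and $W$ on the exits, going from the highest band to the lowest.
Suppose that $W$ is defined on $X_{j+1}$ and has total sum at most $e^\alpha$ there. Let
\begin{equation}\label{eqn:w}
w(y):=\min\Bigl\{1,\ \frac1n+a(y)+e^{-\alpha}\sum_{z\in X_{j+1}:\,(z^-)^\downarrow=y}W(z)\Bigr\}\quad(y\in X_j).
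\end{equation}
The total sum of $w$ on $X_j$ is at most $3$.
Given a positive function $W$ on $X_j$, the {\em score} of $y\in X_j$ at $x\in V_j$ is
\[
\ln W(y)-\alpha\, d_j(x,y)/L_j .
\]
The exit of maximum score at $x$ is the {\em root} of $x$.
The vertices with a common root form a {\em cell}.
For $P\in\cP_j$, let $c(P)$ be the number of cells meeting $P$.
\begin{Lem}\label{lem:cells}
There is a function $W$ on $X_j$ such that every vertex of $V_j$ has a unique root, and
\begin{itemize}
\item[{\rm (1)}] $w\leq W\leq n$ and $\sum_{y\in X_j}W(y)\leq e^\alpha$,
\item[{\rm (2)}] $\sum_{P\in\cP_j}\mu(P)c(P)^2\leq(21\alpha)^2$.
\end{itemize}
\end{Lem}
Fix such a function $W$, and continue with the next band.
From now on the cells are fixed.

For each $x\in V_j$, fix a shortest path $Q(x)$ in $G[V_j]$ from $x$ to its root.
Along $Q(x)$, the score of this root grows at least as fast as any other score.
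So $Q(x)$ lies in the cell of $x$.
In particular, every cell is connected and contains its root.
Compare the score of the root with that of $x^\downarrow$.
By (\ref{eqn:down}) and $1/n\leq W\leq n$, we obtain:
\begin{equation}\label{eqn:radius}
\mbox{$Q(x)$ has length at most $(2\alpha+4)L_j$.}
\end{equation}

Starting from $x_j:=x\in V_j$, let $y_i$ be the root of $x_i$, and let $x_{i-1}:=y_i^-$, for $i=j,j-1,\ldots,0$.
The {\em route} of $x$ is the path that follows $Q(x_j),Q(x_{j-1}),\ldots,Q(x_0)$ and ends at the terminal $x_{-1}$.
Let $\rho(x)$ be its length. By (\ref{eqn:radius}),
\begin{equation}\label{eqn:rho}
\rho(x)\leq5\alpha L_j .
\end{equation}
Define $\hub(x):=y_{j-\alpha}$ if $j\geq\alpha$, and $\hub(x):=x_{-1}$ otherwise.
Let $R(x)$ be the part of the route from $x$ to $\hub(x)$.
All vertices of one cell have the same hub.

\begin{Prop}\label{prop:hubs}
For $q\geq0$ and $r\geq64$, let
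\[
H_j(q,r):=\{\hub(x)\mid x\in P\in\cP_j,\ m(P)\geq e^{-q},\ \rho(x)\geq rL_j\}.
\]
Then $|H_j(q,r)|\leq e^{q-\alpha r/16}$.
\end{Prop}

\subsection{Proofs}\label{subsec:proof_cells}
\begin{proof}[Proof of Lemma~\ref{lem:theta}]
Choose each $\theta_j$ uniformly among its $L_j$ possible values, and fix a pair $st$.
The sum of $L_j$ over its segments is at most $d(s,t)$ plus the sum of $L_j$ over its runs.
A run in $V_j$ is entered by an edge whose ends have $D$-values $\theta_i-1$ and $\theta_i$, where $i\in\{j,j+1\}$.
Charge $L_i\geq L_j$ to this edge.
An edge with $D$-values $l-1$ and $l$, where $L_i\leq l<2L_i$, is charged at most once, and only if $\theta_i=l$.
Its expected charge is at most $1$.
So the expected sum for $st$ is at most $2d(s,t)$.
Multiply by $\lambda(st)/d(s,t)$ and sum over all pairs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
Scan $\cP_j$ in nonincreasing order of $m$.
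Keep a segment if its neighborhood is disjoint from those of all segments kept earlier.
Start with $a=0$.
For each kept segment $P^*$, with first vertex $z$, add $m(P^*)$ to $a(z^\downarrow)$.
The total is at most $1$.

For every $P$, some kept $P^*$ satisfies $m(P^*)\geq m(P)$ and ${\cal N}(P)\cap{\cal N}(P^*)\neq\emptyset$.
Segments have length less than $L_j$.
So every $x\in P$ has $d_j$-distance at most $5L_j$ from the first vertex of $P^*$.
Now apply (\ref{eqn:down}).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cells}]
Let $W(y):=w(y)e^{\xi_y}$, where the $\xi_y$ are independent exponential variables of mean $1$.
Roots are almost surely unique.
With probability at least $1-|X_j|/n\geq3/4$, all $\xi_y$ are at most $\alpha^2$.
The sum of $W(y)$ over the exits with $\xi_y\leq\alpha^2$ has expectation $\alpha^2\sum_yw(y)\leq3\alpha^2$.
So, with probability at least $3/4$, this sum is at most $12\alpha^2\leq e^\alpha$.
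These two events imply (1).

Split $P\in\cP_j$ into at most $\alpha$ vertex-disjoint subpaths of length at most $L_j/\alpha$.
Along each subpath, every finite score changes by at most $1$.
Hence the root of any of its vertices has, at its first vertex, a score within $2$ of the maximum.
By Lemma~\ref{lem:shift} and the Cauchy--Schwarz inequality, $\Ex c(P)^2\leq110\alpha^2$.
So (2) holds with probability at least $3/4$.
The three events have a common outcome.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hubs}]
Take $x$ and $P$ as in the definition of $H_j(q,r)$.
Let $x_i,y_i$ be the vertices that define the route of $x$, and let $r_i:=d_i(x_i,y_i)/L_i$.
At $x$, compare the score of $y_j$ with that of the exit in Lemma~\ref{lem:mass}. This gives
\[
\ln W(y_j)-\alpha r_j\geq -q-9\alpha .
\]
For $i<j$, compare the scores of $y_i$ and $x_i^\downarrow$ at $x_i$.
By (\ref{eqn:down}) and (\ref{eqn:w}),
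\[
\ln W(y_i)-\alpha r_i\geq\ln w(x_i^\downarrow)-4\alpha\geq\min\{0,\ln W(y_{i+1})\}-5\alpha .
\]
By induction on $t$, we obtain
\begin{equation}\label{eqn:chain}
\ln W(y_{j-t})\geq-q+\alpha(r_{j-t}-9-5t)\quad(0\leq t\leq j).
\end{equation}

Some $t$ satisfies $r_{j-t}\geq9+6t+r/8$. Indeed, otherwise
\[
\rho(x)=\sum_{i=0}^j(r_iL_i+1)\leq L_j\sum_{t\geq0}2^{-t}(10+6t+r/8)=(32+r/4)L_j<rL_j .
\]
For this $t$, (\ref{eqn:radius}) gives $t\leq\alpha$.
So $\hub(x)$ is determined by $y_{j-t}$.
By (\ref{eqn:chain}), we have $\ln W(y_{j-t})\geq-q+\alpha t+\alpha r/8$.
By Lemma~\ref{lem:cells}~(1), at most $e^{\alpha+q-\alpha t-\alpha r/8}$ exits in $X_{j-t}$ have such a weight.
Summing over $t$ gives $|H_j(q,r)|\leq2e^{\alpha+q-\alpha r/8}\leq e^{q-\alpha r/16}$, since $r\geq64$.
\end{proof}

\section{Links and detours}\label{sec:links}
In this section we modify the cells at random, and prove Proposition~\ref{prop:main}.
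The modification rarely affects a given vertex (Lemma~\ref{lem:damage}),
but it gives short detours to almost all segments that need them (Proposition~\ref{prop:served}).
These statements are proved in Section~\ref{subsec:proof_links}.

\subsection{The random retraction}
A vertex $x\in V_j$ is {\em far} if $\rho(x)\geq64L_j$.
A segment $P$ is {\em active} if it contains a far vertex.
In this case, let $u_P$ and $v_P$ be its first and last far vertices,
and call $P\cup R(u_P)\cup R(v_P)$ the {\em trace} of $P$.

Select each active segment $P$, in all bands and independently, with probability
\[
p(P):=e^{-\alpha}\mu(P)/m(P).
\]
A selected segment is a {\em link} if no other selected segment meets its trace.

Let $P$ be a link such that $u_P$ and $v_P$ lie in different cells.
Take a minimal subpath of $P$ that joins the disjoint paths $Q(u_P)$ and $Q(v_P)$.
Its interior, which may be empty, is the {\em bridge} of $P$.
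Other links have no bridge.
By minimality and the definition of links, bridges are pairwise disjoint, and
\begin{equation}\label{eqn:avoid}
\mbox{no bridge meets $R(u_P)\cup R(v_P)$ for any link $P$.}
\end{equation}
Delete all bridges from each cell, and call the remaining components {\em fragments}.
Regroup each band as follows.
\begin{itemize}
\item[(a)] A fragment that contains the root of its cell starts a {\em group} with this root.
\item[(b)] The bridge of $P$ joins the group that contains $Q(u_P)$. This group exists by (\ref{eqn:avoid}).
\item[(c)] Every other fragment is adjacent to a bridge in the same band, since its cell is connected.
It joins the group of one such bridge.
\end{itemize}
The groups are connected and partition the band.
Let $\pi$ fix $T$.
Going from the lowest band upward, define $\pi(x):=\pi(y^-)$ for every $x$ in the group with root $y$.
Then $\pi$ is a connected retraction.
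For $x\notin T$, let
\[
\tau(x):=\pi(\hub(x)),\qquad\delta(x):=d_\pi(\pi(x),\tau(x)).
\]

\begin{Lem}\label{lem:damage}
Let $x\in V_j$ and $P\in\cP_j$.
\begin{itemize}
\item[{\rm (1)}] $d(x,\pi(x))\leq14\alpha L_j$ and $d(x,\tau(x))\leq\rho(x)+L_j$.
\item[{\rm (2)}] The expected number of selected segments meeting $P$ is at most $e^{-\alpha}$.
The expected number meeting $R(x)$ is at most $3\alpha^2e^{-\alpha}$.
\item[{\rm (3)}] $\Ex\delta(x)\leq L_j$.
\item[{\rm (4)}] If $P$ is a link, then $d_\pi(\tau(u_P),\tau(v_P))\leq\rho(u_P)+\rho(v_P)+3L_j$.
\end{itemize}
\end{Lem}

An active segment $P\in\cP_j$ is {\em served} if $d_\pi(\tau(u_P),\tau(v_P))\leq740\alpha L_j$.
Let $f(P)$ be the probability that $P$ is not served.
For an inactive segment, let $f(P):=0$.
\begin{Prop}\label{prop:served}
For every $j$, we have $\sum_{P\in\cP_j}\mu(P)f(P)\leq\alpha^{-2}$.
\end{Prop}

\subsection{Proof of the upper bound (Proposition~\ref{prop:main})}
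Let $zz'$ be an edge in $V_j$.
The classes of $z$ and $z'$ are equal or adjacent. Hence
\[
d_\pi(\pi(z),\pi(z'))=d(\pi(z),\pi(z'))\leq\delta(z)+d(\tau(z),\tau(z'))+\delta(z').
\]
By the triangle inequality and Lemma~\ref{lem:damage}~(1),
\begin{equation}\label{eqn:edge}
d_\pi(\tau(z),\tau(z'))\leq2\delta(z)+2\delta(z')+\rho(z)+\rho(z')+3L_j .
\end{equation}
By Lemma~\ref{lem:damage}~(3) and (\ref{eqn:rho}),
the right hand side has expectation $O(\alpha L_j)$.
If neither $z$ nor $z'$ is far, its expectation is at most $135L_j$.

Consider a subpath of $P\in\cP_j$.
From its first vertex, jump to its last vertex in the same cell, take one edge, and repeat.
We reach the end after at most $c(P)$ edges, and these edges do not depend on the selection.
Since $\tau$ is constant on cells, the sum of (\ref{eqn:edge}) over these edges
bounds the $d_\pi$-distance between the $\tau$-images of the two ends.

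Let $x,x'$ be the ends of an active segment $P\in\cP_j$.
The parts of $P$ strictly before $u_P$ and strictly after $v_P$ have no far vertex.
They contribute $O(c(P)L_j)$ to $\Ex d_\pi(\tau(x),\tau(x'))$.
The edge entering $u_P$ and the edge leaving $v_P$ contribute $O(\alpha L_j)$.
For the part from $u_P$ to $v_P$, we use the jumps only when $P$ is not served. This gives
\[
\Ex d_\pi(\tau(u_P),\tau(v_P))\leq740\alpha L_j+c(P)\bigl(4+(10\alpha+3)f(P)\bigr)L_j .
\]
Adding $\Ex\delta(x)$ and $\Ex\delta(x')$, we obtain
\begin{equation}\label{eqn:segment}
\Ex d_\pi(\pi(x),\pi(x'))=O\bigl(\alpha+c(P)+\alpha\,c(P)f(P)\bigr)L_j .
\end{equation}
This also holds for an inactive segment, which has no far vertex.

By Lemma~\ref{lem:cells}~(2), Proposition~\ref{prop:served}, $f^2\leq f$, and the Cauchy--Schwarz inequality,
\[
\sum_{P\in\cP_j}\mu(P)c(P)\leq21\alpha,\qquad\sum_{P\in\cP_j}\mu(P)c(P)f(P)\leq21 .
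\]
Since $\omega(P)\leq2\Omega_j\mu(P)$, the $\omega$-weighted sum of (\ref{eqn:segment}) over $\cP_j$ is $O(\alpha L_j\Omega_j)$.

The shortest path of a pair $st$ consists of its segments and some further edges $zz'$.
Such an edge costs $d_\pi(\pi(z),\pi(z'))\leq1+d(z,\pi(z))+d(z',\pi(z'))$.
Each of $z,z'$ is a terminal or an end of a segment.
By Lemma~\ref{lem:damage}~(1), these edges cost at most $d(s,t)$ in total,
plus $28\alpha L_j$ for each segment in $V_j$.
Therefore, by Lemma~\ref{lem:theta},
\[
\Ex\sum_{st}\lambda(st)\frac{d_\pi(s,t)}{d(s,t)}\leq1+O(\alpha)\sum_jL_j\Omega_j=O(\alpha)=O(\sqrt{\log k}).
\]
Some outcome $\pi$ attains this bound. $\Box$

\subsection{Proofs}\label{subsec:proof_links}
\begin{proof}[Proof of Lemma~\ref{lem:damage}]
(1). Let $y$ be the root of the group of $x$.
To go from $x$ to $y^-$, it suffices to cross one cell, follow one bridge, follow one path $Q(u_P)$, and take one more edge.
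By (\ref{eqn:radius}), we have $d(x,y^-)\leq3(2\alpha+4)L_j+3L_j\leq7\alpha L_j$.
Summing over the bands $j,j-1,\ldots,0$ gives the first inequality.
The hub of $x$ is a terminal or lies in $V_{j-\alpha}$.
So $d(\hub(x),\tau(x))\leq14\alpha2^{-\alpha}L_j\leq L_j$, which gives the second.

(2). Let $Z$ be a path in $V_i$ with at most $L_i$ vertices,
and let ${\cal S}$ be the family of active segments meeting $Z$.
Every $P'\in{\cal S}$ satisfies ${\cal S}\subseteq{\cal N}(P')$, and so $m(P')\geq\mu({\cal S})$.
Hence $\sum_{P'\in{\cal S}}p(P')\leq e^{-\alpha}$.
The segment $P$ is one such path $Z$.
By (\ref{eqn:radius}), the nonterminal vertices of $R(x)$ are covered by at most $(\alpha+1)(2\alpha+5)\leq3\alpha^2$ such paths.

(3). Suppose that $t$ bridges meet $R(x)$.
Walk along $R(x)$.
On reaching a bridge, jump to the last vertex of $R(x)$ in this bridge; this does not change the class.
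Two consecutive vertices in the same band and outside all bridges lie in one fragment.
A root $y$ outside all bridges satisfies $\pi(y)=\pi(y^-)$.
So the class changes only on edges that enter or leave a bridge, and hence at most $2t$ times.
By (1), each change costs at most $29\alpha L_j$.
By (2), $\Ex\delta(x)\leq58\alpha\cdot3\alpha^2e^{-\alpha}L_j\leq L_j$.

(4). By (\ref{eqn:avoid}) and the proof of (3), we have $\tau(u_P)=\pi(u_P)$ and $\tau(v_P)=\pi(v_P)$.
These two classes are equal or adjacent, by rule (b).
Hence their $d_\pi$-distance equals their $d$-distance. Now use (1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:served}]
The {\em type} of an active segment $P\in\cP_j$ is the triple $(q,r,r')$,
where $q$ is an integer and $r,r'$ are powers of $2$ such that
\[
e^{-q}\leq m(P)<e^{1-q},\qquad rL_j\leq\rho(u_P)<2rL_j,\qquad r'L_j\leq\rho(v_P)<2r'L_j .
\]
Then $0\leq q\leq\alpha^2$ and $64\leq r,r'\leq5\alpha$.
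So there are at most $\alpha^3$ types.
Fix one, and let ${\cal C}$ be the family of its segments.
We assume $r\leq r'$; the other case is symmetric. Let
\[
b:=\lceil e^{\alpha r'/32}\rceil,\qquad\kappa:=\lceil32\alpha/r'\rceil .
\]

For a selection $S$, form a bipartite multigraph on disjoint copies of $H_j(q,r)$ and $H_j(q,r')$.
Each link $P\in{\cal C}$ is an edge from $\hub(u_P)$ to $\hub(v_P)$.
Call such a link {\em essential} if it lies on no cycle of length at most $4\kappa$.
The essential links form a multigraph with no such cycle.
By Proposition~\ref{prop:hubs}, we have $|H_j(q,r')|<e^{\alpha^2}\leq b^\kappa$.
By Lemma~\ref{lem:moore} and Proposition~\ref{prop:hubs}, for every $S$ the number of essential links is at most
\begin{equation}\label{eqn:essential}
e^{q-\alpha r/16}+b\,e^{q-\alpha r'/16}\leq3e^{q-2\alpha}.
\end{equation}

We now argue as in the sampling lemma for spanning trees~\cite{KKT}.
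Let $S$ be the random selection.
For $P\in{\cal C}$, let $g(P)$ be the probability that $P$ is an essential link of the selection $S\cup\{P\}$.
By independence, $P$ is an essential link of $S$ with probability $p(P)g(P)$.
Hence $\sum_{P\in{\cal C}}p(P)g(P)$ is at most (\ref{eqn:essential}).
Since $p(P)\geq e^{q-1-\alpha}\mu(P)$, we obtain
\begin{equation}\label{eqn:g}
\sum_{P\in{\cal C}}\mu(P)g(P)\leq9e^{-\alpha}.
\end{equation}

Suppose that $P$ is a link of $S\cup\{P\}$ and is not essential.
Then its two hubs are joined by a path of at most $4\kappa$ other links of $S\cup\{P\}$ in ${\cal C}$.
These are also links of $S$, because removing a selected segment destroys no other link.
By Lemma~\ref{lem:damage}~(4), for the retraction defined by $S$,
\[
d_\pi(\tau(u_P),\tau(v_P))\leq4\kappa\cdot5r'L_j\leq20(32\alpha+r')L_j\leq740\alpha L_j .
\]
So $P$ is served.
By Lemma~\ref{lem:damage}~(2), $P$ fails to be a link of $S\cup\{P\}$ with probability at most $7\alpha^2e^{-\alpha}$.
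Therefore $f(P)\leq7\alpha^2e^{-\alpha}+g(P)$.
Summing (\ref{eqn:g}) over all types gives
\[
\sum_{P\in\cP_j}\mu(P)f(P)\leq(7\alpha^2+9\alpha^3)e^{-\alpha}\leq\alpha^{-2}.\qedhere
\]
\end{proof}

\section{The lower bound}\label{sec:lower}
As in \cite{CKR,ChenTan}, we attach terminals by long pendant edges to a graph of bounded degree.
Our analysis uses only that a minor has few edges.
It adapts the cell sampling method from lower bounds for data structures~\cite{Larsen,PTW},
and uses the foldings of Stallings~\cite{Stallings}.

\subsection{The instance}
We need two known facts.
First, fix a prime $p\equiv1\pmod 4$ with $\Delta:=p+1\geq2^{16}$.
For every large $k$, the construction of \cite{LPS} gives a simple $\Delta$-regular graph $H$
with $N\in[\sqrt k,k]$ vertices and girth $g=\Omega(\log N)$.
All eigenvalues of its transition matrix, except the largest one, have absolute value at most $2/\sqrt\Delta\leq1/128$.

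Second, let $x_0,x_1,\ldots$ be the simple random walk on $H$ from a uniform start,
and let $B$ be a set of at most $N/128$ vertices.
The expander walk bound \cite[Theorem 3.10]{HLW} gives, for every finite nonempty set $I$ of times,
\begin{equation}\label{eqn:walk}
\Pr[x_i\in B\mbox{ for all }i\in I]\leq(1/128+1/128)^{|I|-1}.
\end{equation}

Let $\ell$ be the largest even integer with $\ell^2\leq g$.
Give the edges of $H$ length $1$.
Obtain $G$ by joining each vertex $x$ of $H$ to a new terminal $\hat x$ by an edge of length $\ell$.
Then $d(\hat x,\hat y)=2\ell+d_H(x,y)$ for $x\neq y$.
To have exactly $k$ terminals, one can attach further terminals as leaves to one of these.
They are leaves of every minor $M_\pi$ and shorten no path, so we ignore them.

Let ${\cal W}$ be the set of nonbacktracking walks of length $\ell$ in $H$.
We have $|{\cal W}|\geq N\Delta^\ell2^{-\ell}$.
By the girth, the ends $x,y$ of each such walk satisfy $d(\hat x,\hat y)=3\ell$.
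\begin{Prop}\label{prop:lower}
There is a constant $c>0$ such that, for large $k$ and every connected retraction $\pi$ of $G$,
the ends $x,y$ of at least half of the walks in ${\cal W}$ satisfy $d_\pi(\hat x,\hat y)>2c\ell^2$.
\end{Prop}
Average over ${\cal W}$.
For every random $\pi$, some pair then has expected distortion at least $c\ell/3=\Omega(\sqrt{\log k})$.
This completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of Proposition~\ref{prop:lower}}
Identify $\hat x$ with $x$, so that $M_\pi$ is a graph on the vertices of $H$.
It has at most $\Delta N/2+N\leq\Delta N$ edges.
Say that a set $F$ of edges of $M_\pi$ {\em generates} a walk in ${\cal W}$
if $F$ contains a path between its ends whose length in $M_\pi$ is at most $g/2$.
\begin{Lem}\label{lem:fold}
If $|F|\leq N/512$, then $F$ generates at most $2^{1-\ell}|{\cal W}|$ walks.
\end{Lem}
\begin{proof}
Consider the graph formed by $F$, and call its at most $2|F|$ vertices {\em marked}.
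Replace each edge $xy$ by a path of length $d_H(x,y)$, and map it onto a shortest path of $H$.
This gives a graph with a homomorphism to $H$.
While two edges at a common vertex have the same image, identify them, together with their other ends.
Let $Y$ be the resulting graph; a vertex of $Y$ is marked if it comes from a marked vertex.
The map $Y\to H$ is injective on the edges at each vertex.

The number of edges minus the number of vertices is initially at most $|F|$, and no identification increases it.
Hence $\sum_z(\deg z-2)\leq2|F|$ in $Y$.
There is no isolated vertex.
An unmarked vertex has two edges with different images, and so has degree at least $2$.
Thus at most $4|F|\leq N/128$ vertices of $Y$ have degree at least $3$.
Let $B$ be their image in $H$.

Suppose that $F$ generates $P\in{\cal W}$.
The corresponding path in $F$ gives a walk in $Y$ from a marked vertex.
Remove its backtracks.
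Its image is then a nonbacktracking walk in $H$ of length at most $g/2$, with the same ends as $P$.
Since $g/2+\ell<g$, this image is $P$.
So $P$ lifts to a nonbacktracking walk in $Y$ from one of at most $N$ marked vertices.

At a vertex of degree $2$, such a walk has only one continuation.
So at most $N\Delta^{1+\ell/2}\leq N\Delta^\ell4^{-\ell}$ lifts
visit vertices of degree at least $3$ at no more than $\ell/2$ of the times $1,\ldots,\ell-1$.
For any other lift, $P$ lies in $B$ at $\ell/2+1$ or more of these times.
By (\ref{eqn:walk}), the number of such $P$ is at most $N\Delta^\ell\,2^\ell\,64^{-\ell/2}=N\Delta^\ell4^{-\ell}$.
The sum of the two bounds is at most $2^{1-\ell}|{\cal W}|$.
\end{proof}

Let $\sigma:=1/(1024\Delta)$, and define $c\in(0,1/4)$ by $\sigma^c=2^{-1/2}$.
Put each edge of $M_\pi$ into $F$ independently with probability $\sigma$.
By the Chernoff bound, $|F|>N/512$ has probability at most $e^{-N/3072}\leq2^{1-\ell}$.
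By Lemma~\ref{lem:fold}, the expected fraction of generated walks is at most $2^{2-\ell}$.

Suppose that the ends of a walk in ${\cal W}$ have $d_\pi$-distance at most $2c\ell^2\leq g/2$.
Every edge of $M_\pi$ has length at least $2\ell$, so a shortest path between these ends has at most $c\ell$ edges.
The walk is therefore generated with probability at least $\sigma^{c\ell}=2^{-\ell/2}$.
Hence the fraction of such walks is at most $2^{2-\ell/2}$, which is less than $1/2$ for large $k$. $\Box$

\section{Concluding remark}\label{sec:concluding}
We have determined the expected distortion of Steiner point removal up to a constant factor.
Together with \cite{ChenZhu}, this separates two ways of measuring a random $0$-extension.
The optimal exponent of $\log k$ is $1$ for the stretch of edges, and $1/2$ for distances in the minor.

The worst-case version remains open, with $\Omega(\sqrt{\log k})\leq\gamma_{\max}(k)\leq O(\log k)$.
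In our construction a small fraction of the segments may meet many cells or may fail to be served,
and we do not know how to repair all of them in one minor.
Proposition~\ref{prop:main} does restrict how a larger lower bound could be proved:
it cannot come from averaging over any fixed distribution of terminal pairs.

\end{document}
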